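\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{defi*}{Definition}
\newtheorem*{bottsamelson}{Bott--Samelson Theorem}
\newtheorem*{theoremone}{Theorem 1}
\newtheorem*{theoremtwo}{Theorem 2}
\newtheorem*{theoremthree}{Theorem 3}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\RP}{\mathbb{RP}}
\DeclareMathOperator{\lk}{lk}

\begin{document}

\title{Wadsley's Theorem at a Single Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Wadsley's Theorem says that if every geodesic of a connected Riemannian manifold is closed, then the geodesics have a common period (\cite{Wa}, see also \cite[Appendix A]{Be}). The corresponding statement for general flows is false, even on compact manifolds \cite{Su}. We show that the theorem remains true when both its hypothesis and its conclusion are restricted to the geodesics through one point, and we draw consequences for the topology of the manifold and for the shape of these geodesics on surfaces.

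Throughout, $M$ is a smooth, complete, connected Riemannian manifold of dimension $n\geq 2$. We write $SM$ for its unit tangent bundle, $S_pM$ for the fiber over $p\in M$, and $\gamma_v$ for the geodesic with initial velocity $v\in SM$. A geodesic is \textit{closed} if it is periodic.

The work of Bott \cite{Bo} and Samelson \cite{Sa} shows that the geodesics through one point can control the topology of $M$. It was extended by B\'erard-Bergery \cite{BB}, and the following form is contained in \cite[Theorem 1.13]{FLS}.

\begin{bottsamelson}
Suppose that there are $p\in M$ and $T>0$ with $\gamma_v(T)=p$ for all $v\in S_pM$. Then $M$ is compact, $\pi_1(M)$ is finite, and the universal cover of $M$ has the integral cohomology ring of a compact rank one symmetric space.
\end{bottsamelson}

In 1978, Besse asked whether such a common time $T$ exists as soon as each geodesic from $p$ comes back to $p$ \cite[Question 7.70]{Be}. Bauermeister \cite{Ba} proved that it does for real-analytic metrics, and that for smooth metrics $\pi_1(M)$ is finite if the return times are assumed to be bounded. Our first theorem answers Besse's question when the geodesics are closed, in every dimension and with neither of these assumptions.

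\begin{thm}\label{pointed}
If every geodesic through a point $p\in M$ is closed, then these geodesics have a common period.
\end{thm}

In particular, no hypothesis on the lengths is needed to reach the conclusion of Bott and Samelson.

\begin{cor}\label{topology}
If every geodesic through some point of $M$ is closed, then $M$ is compact, $\pi_1(M)$ is finite, and the universal cover of $M$ has the integral cohomology ring of a compact rank one symmetric space.
\end{cor}

Wadsley's argument concerns a manifold foliated by circles. It does not apply here, since the orbits through $S_pM$ fill a null set in $SM$ which is not known in advance to be a submanifold, or even to be closed. We use instead that the geodesic flow is a Reeb flow for which $S_pM$ is Legendrian. The proof works in that generality, and it allows a set of directions about which nothing is assumed.

\begin{defi*}[Thin Sets]
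A subset of an $m$-manifold is \textit{thin} if it is a countable union of sets of finite $(m-1)$-dimensional Hausdorff measure.
\end{defi*}

This does not depend on the Riemannian metric used to define the measure. A countable union of smooth hypersurfaces is thin, and when $m=1$ the thin sets are the countable sets.

\begin{thm}[Legendrian Version]\label{legendrian}
Let $\phi^t$ be a complete Reeb flow and let $L$ be a connected Legendrian submanifold of positive dimension. If the non-periodic points of $L$ form a thin set, then there is $T>0$ such that $\phi^T(v)=v$ for every $v\in L$. Outside a thin subset of $L$, the least period is $T$.
\end{thm}

Besides fibers of $SM$, this covers Finsler metrics on closed manifolds and each component of the unit normal bundle of a submanifold. It does not extend to arbitrary connected families of directions. For $n\geq 4$ we construct metrics on $\Sp^n$ for which a smooth sphere of codimension two in $S_pM$ consists of directions of closed geodesics with unbounded least periods.

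Gromoll and Grove \cite{GrGr} showed that when all geodesics on $\Sp^2$ are closed, they are simple and of equal length. On $\RP^2$ the same hypothesis forces constant curvature \cite{Pr}. Our last result is that the theorem of Gromoll and Grove also holds one point at a time.

\begin{thm}[Simplicity in Dimension 2]\label{surfaces}
Let $M$ be a surface, and suppose that $\gamma_v$ is closed for all but countably many $v\in S_pM$. Then $M$ is diffeomorphic to $\Sp^2$ or $\RP^2$, and all geodesics through $p$ are simple closed curves of the same length.
\end{thm}

\section{Unipotent Periods}\label{periods}

In this section we attach to periodic points of a flow a distinguished period that behaves well under limits. The least period does not, since closed orbits can converge to a multiple cover of a shorter one.

Let $\phi^t$ be the flow of a smooth, complete, nowhere vanishing vector field $X$ on a manifold $N$. If $t>0$ is a period of $v$, then $d\phi^t_v$ is an automorphism of $T_vN$. Recall that it is \textit{unipotent} if all of its complex eigenvalues equal $1$.

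\begin{defi*}[Unipotent Period]
For $v\in N$, let $\tau(v)$ be the least $t>0$ such that $\phi^t(v)=v$ and $d\phi^t_v$ is unipotent. If there is no such $t$, set $\tau(v)=\infty$.
\end{defi*}

If $v$ has least period $l$, then $d\phi_v^{kl}$ is unipotent exactly when all eigenvalues of $d\phi^l_v$ are $k$-th roots of unity. The periods of $v$ with unipotent differential are therefore the positive integer multiples of $\tau(v)$.

The telescoping sum in the next proof goes back to Shub and Sullivan \cite{ShSu}. It also underlies the theory of virtual periods of Chow, Mallet-Paret and Yorke \cite{CMY}.

\begin{lem}[No Period Is Lost in the Limit]\label{closed}
If $v_j\to v$ and $\tau(v_j)\to t<\infty$, then $\tau(v)=t$. Consequently $\tau^{-1}([a,b])$ is closed in $N$ whenever $0\leq a\leq b<\infty$.
\end{lem}

\begin{proof}
Since $X(v)\neq 0$, the periods of points near $v$ are bounded away from zero, so $t>0$. By continuity $\phi^t(v)=v$ and $d\phi^t_v$ is unipotent. Thus $t=k\tau(v)$ for some integer $k\geq 1$, and we have to show that $k=1$.

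Put $s_j=\tau(v_j)/k$ and $f_j=\phi^{s_j}$, and let $A=d\phi^{\tau(v)}_v$. For $0\leq i\leq k$, the maps $f_j^i$ converge in $C^1$ near $v$ to $\phi^{i\tau(v)}$, which fixes $v$ and has differential $A^i$ there. In particular $f_j^i(v_j)\to v$. In a coordinate chart around $v$, we therefore have for large $j$ and $0\leq i<k$ that
$$f_j^{i+1}(v_j)-f_j^i(v_j)=B_{i,j}\big(f_j(v_j)-v_j\big),$$
where $B_{i,j}$ is the average of the differential of $f_j^i$ over the segment from $v_j$ to $f_j(v_j)$. As $j\to\infty$, $B_{i,j}\to A^i$. Summing over $i$ and using $f_j^k(v_j)=v_j$ gives
$$\Big(\sum_{i=0}^{k-1}B_{i,j}\Big)\big(f_j(v_j)-v_j\big)=0.$$
The matrix on the left tends to $I+A+\dots+A^{k-1}$, whose only eigenvalue is $k$. It is thus invertible for large $j$, and then $f_j(v_j)=v_j$.

The $k$-th power of $(df_j)_{v_j}$ is unipotent, so the eigenvalues of $(df_j)_{v_j}$ are $k$-th roots of unity. They tend to $1$, because $(df_j)_{v_j}\to A$, so for large $j$ they all equal $1$. Hence $\tau(v_j)\leq s_j=\tau(v_j)/k$, and $k=1$.
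\end{proof}

\section{Legendrian Submanifolds of Periodic Points}\label{reeb}

Here we prove Theorems \ref{pointed} and \ref{legendrian}, and then give the example mentioned in the introduction. For surfaces with bounded geodesic combinatorics, Biringer and Schmidt \cite[Section 4]{BiSc} obtain a common period on certain arcs of $S_pM$ by bounding the least periods, choosing a period continuously, and applying the first variation formula. Their bound comes from a bound on self-intersections. In our argument the continuous choice is $\tau$, the first variation appears in Lemma \ref{sard}, and no bound is needed in advance.

Let $\alpha$ be a smooth contact form on a $(2m+1)$-manifold $N$, where $m\geq1$. Its Reeb field $X$ is defined by $\alpha(X)=1$ and $d\alpha(X,\cdot)=0$. We assume that its flow $\phi^t$ is complete; this flow preserves $\alpha$. Let $L\subset N$ be Legendrian, that is, an embedded $m$-manifold tangent to $\ker\alpha$. Then each $T_vL$ is a Lagrangian subspace of the symplectic vector space $(\ker\alpha_v,d\alpha)$. Set
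$$P=\{(v,t)\in L\times(0,\infty) \ | \ \phi^t(v)=v\}.$$

\begin{lem}\label{unipotent}
If $(v,t)\in P$ and $d\phi^t_v$ fixes every vector of $T_vL$, then $d\phi^t_v$ is unipotent.
\end{lem}

\begin{proof}
The map $A=d\phi^t_v$ fixes $X(v)$ and preserves $\ker\alpha_v$ and $d\alpha$. For $\eta\in\ker\alpha_v$ and $\xi\in T_vL$,
$$d\alpha(A\eta-\eta,\xi)=d\alpha(A\eta,A\xi)-d\alpha(\eta,\xi)=0.$$
Since $T_vL$ is Lagrangian, $A\eta-\eta\in T_vL$. It follows that $(A-I)^2=0$.
\end{proof}

The hypothesis of Lemma \ref{unipotent} can fail only on a small set.

\begin{lem}\label{generic}
There is a thin set $E\subset L$ such that for each periodic point $v\in L\setminus E$, the least period of $v$ equals $\tau(v)$.
\end{lem}

\begin{proof}
Let $P'$ consist of those $(v,t)\in P$ for which $d\phi^t_v$ moves some vector of $T_vL$, and let $E$ be the projection of $P'$ to $L$. By Lemma \ref{unipotent}, it is enough to show that $E$ is thin.

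Given $(v,t)\in P'$, choose $\xi\in T_vL$ with $\eta=d\phi^t_v(\xi)-\xi\neq0$. The vector $\eta$ lies in $\ker\alpha$, so it is not a multiple of $X(v)$. On a flow box around $v$ there is therefore a smooth function $h$ with $Xh=0$ and $dh_v(\eta)\neq 0$. The function $h\circ\phi^t-h$ is defined near $v$ in $L$, and its derivative in the direction $\xi$ is $dh_v(\eta)$. So near $v$ its zero set is a smooth hypersurface $H\subset L$.

If $(w,s)\in P$ is close to $(v,t)$, then $\phi^t(w)=\phi^{t-s}(w)$ is joined to $w$ by a short orbit segment in the flow box. Thus $h(\phi^t(w))=h(w)$, and $w\in H$. We have found a neighborhood of $(v,t)$ in $P$ that projects into a hypersurface. Countably many such neighborhoods cover $P'$, so $E$ is thin.
\end{proof}

The next lemma is a case of the familiar fact that the periods of a Reeb flow form a null set. We include the proof.

\begin{lem}\label{sard}
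The periods of points of $L$ form a set of measure zero in $\R$.
\end{lem}

\begin{proof}
Fix $(v,t)\in P$, and take coordinates $(x,y)\in\R^m\times\R^{m+1}$ around $v$ in which $L=\{y=0\}$. At points of $L$ we have $\alpha=\sum a_i(x)\,dy_i$. The function $z=\sum a_i(x)y_i$ therefore satisfies $z=0$ and $dz=\alpha$ at these points.

For $(w,s)\in L\times\R$ near $(v,t)$, put $F(w,s)=z(\phi^s(w))$. Since $\partial_sF(v,t)=\alpha(X)=1$, the zero set of $F$ near $(v,t)$ is the graph $s=\theta(w)$ of a smooth function. Any nearby $(w,s)\in P$ lies on this graph. At such a point the derivative of $F$ in a direction $\xi\in T_wL$ is
$$\alpha(d\phi^s_w(\xi))=\alpha(\xi)=0,$$
so $s$ is a critical value of $\theta$. Now cover $P$ by countably many of these neighborhoods and apply Sard's Theorem.
\end{proof}

We will use two classical facts. The first is Sierpi\'nski's Theorem \cite[Theorem 6.1.27]{En}: if a compact interval is the union of countably many pairwise disjoint closed sets, then only one of them is non-empty. The second follows from Eilenberg's inequality \cite[Theorem 7.7]{Ma}: a Lipschitz map to $\R^{m-1}$, defined on a subset of $\R^m$ with finite $(m-1)$-dimensional Hausdorff measure, has finite fibers over almost all points.

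\begin{theoremtwo}[Legendrian Version]
Let $\phi^t$ be a complete Reeb flow and let $L$ be a connected Legendrian submanifold of positive dimension. If the non-periodic points of $L$ form a thin set, then there is $T>0$ such that $\phi^T(v)=v$ for every $v\in L$. Outside a thin subset of $L$, the least period is $T$.
\end{theoremtwo}

\begin{proof}
We will show that
\begin{equation}\label{constant}
\tau \text{ is equal to a finite constant } T \text{ on } L.
\end{equation}
Together with Lemma \ref{generic}, this gives both assertions. By the hypothesis and the same lemma, the set $Z=\{v\in L \ | \ \tau(v)=\infty\}$ is thin.

Consider first a compact arc $J\subset L$ for which $J\cap Z$ is countable. By Lemma \ref{sard}, there is a sequence $0=K_0<K_1<K_2<\dots$ tending to infinity, none of whose terms is a period of a point of $L$. The sets
$$J\cap\tau^{-1}([K_i,K_{i+1}]),\qquad i\geq 0,$$
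are pairwise disjoint, and they are closed by Lemma \ref{closed}. Along with the individual points of $J\cap Z$, they partition $J$ into countably many closed sets. By Sierpi\'nski's Theorem, one member of this partition is all of $J$. So $\tau$ is finite on $J$. If it took two different values there, we could have chosen $K_1$ strictly between them, and two members of the partition would be non-empty. Hence $\tau$ is constant on $J$.

Now identify a neighborhood of any given point of $L$ with an open ball $B\subset\R^m$. A thin set has measure zero, so we can pick $v_0\in B\setminus Z$. Almost every ray from $v_0$ meets $Z\cap B$ in a countable set. This is clear if $m=1$. If $m\geq2$, cut $Z\cap B$ into countably many pieces of finite $(m-1)$-dimensional measure, each at positive distance from $v_0$ and projecting radially into a small chart of $\Sp^{m-1}$, and apply Eilenberg's inequality to the radial projection of each piece.

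By the case of arcs, $\tau=\tau(v_0)$ on the intersection of each such ray with $B$. These intersections are dense in $B$, and $\tau^{-1}(\tau(v_0))$ is closed by Lemma \ref{closed}, so $\tau=\tau(v_0)$ on all of $B$. Thus $\tau$ is finite and locally constant on the connected manifold $L$, which proves \eqref{constant}.
\end{proof}

The Riemannian statement follows at once.

\begin{theoremone}
If every geodesic through a point $p\in M$ is closed, then these geodesics have a common period.
\end{theoremone}

\begin{proof}
Let $\pi:SM\to M$ be the projection. The geodesic flow is the Reeb flow of the contact form $\alpha_v(\xi)=\langle v,d\pi(\xi)\rangle$. The fiber $S_pM$ is Legendrian, and it is connected because $n\geq2$. So Theorem \ref{legendrian} applies.
\end{proof}

Combining this with the Bott--Samelson Theorem gives Corollary \ref{topology}. In both statements it is enough to assume that the directions of non-closed geodesics form a thin subset of $S_pM$.

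\subsection{A sphere of directions with no common period}
Let $n\geq4$. We construct a metric on $\Sp^n$ and a smoothly embedded $(n-3)$-sphere of unit vectors at one point whose geodesics are all closed, with unbounded least periods. The plan is to give the normal bundle of a great $\Sp^{n-2}$ a little holonomy. A geodesic inside $\Sp^{n-2}$ does not notice this, while one tilted out of $\Sp^{n-2}$ by any small angle closes up only when the holonomy does.

Write the points of $\Sp^n\subset\R^{n-1}\times\C$ as $(\cos r\cdot y,\ \sin r\cdot e^{i\vartheta})$, with $y\in\Sp^{n-2}$ and $0\leq r\leq\pi/2$. Let $g_0$ be the round metric on $\Sp^{n-2}$ and $\beta$ a smooth $1$-form on it. Let $\chi(r)$ be a smooth function equal to $1$ for $r\leq\pi/4$ and to $0$ near $\pi/2$. Consider
$$g=dr^2+\cos^2r\;g_0+\sin^2r\,\big(d\vartheta-\chi(r)\beta\big)^2.$$
Since $\sin^2r$, $\sin^2r\,d\vartheta$ and $\chi\beta$ are smooth on $\Sp^n$, so is $g$. It is positive definite, because it agrees with the round metric where $r=0$ or $r=\pi/2$.

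Fix $p=(y_0,0)$. For a unit vector $u\in T_{y_0}\Sp^{n-2}$, put $y(s)=\cos s\cdot y_0+\sin s\cdot u$ and $\vartheta(s)=\int_0^s\beta(\dot y)$, and let $H(u)=\vartheta(2\pi)$. The map
$$(s,r)\mapsto\big(\cos r\cdot y(s),\ \sin r\cdot e^{i\vartheta(s)}\big),\qquad s\in\R,\quad |r|<\pi/4,$$
is an isometric immersion of the strip with metric $dr^2+\cos^2r\,ds^2$, and it is totally geodesic. Indeed, where $r\neq0$, forgetting $\vartheta$ is a Riemannian submersion to an open subset of the round $\Sp^{n-1}$. The strip is horizontal and projects into a great $2$-sphere, and horizontal lifts of geodesics are geodesics. At $r=0$ the second fundamental form vanishes by continuity.

The strip is the universal cover of an equatorial band in the round $\Sp^2$. So for $0\leq\epsilon<\pi/4$, the geodesic with initial velocity $v(u,\epsilon)=(\cos\epsilon\cdot u,\ \sin\epsilon)$ passes through $p$ exactly at the times $2\pi k$, $k\in\Z$, with velocity
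$$\big(\cos\epsilon\cdot u,\ \sin\epsilon\cdot e^{ikH(u)}\big).$$
Its least period is $2\pi$ if $\epsilon=0$. It is $2\pi q$ if $\epsilon>0$ and $H(u)=2\pi/q$ for a positive integer $q$.

It remains to choose $\beta$. In an open hemisphere of the unit sphere $\Sp^{n-3}\subset T_{y_0}\Sp^{n-2}$, take infinitely many open balls $B_j$, and smooth functions $\rho_j$ with disjoint supports in that hemisphere such that $\rho_j=1$ on $B_j$. If the integers $q_j$ grow fast enough, then $b=\sum(2\pi/q_j)\rho_j$ is smooth. In polar coordinates $(s,u)$ around $y_0$, set $\beta=b(u)\psi(s)\,ds$, where $\psi$ is smooth, has compact support in $(0,\pi)$ and has integral $1$. Then $H(u)=b(u)-b(-u)$, which equals $2\pi/q_j$ on $B_j$. Finally, let $\epsilon:\Sp^{n-3}\to[0,\pi/4)$ be a smooth function that is positive exactly on $\bigcup B_j$. The embedding $u\mapsto v(u,\epsilon(u))$ has the required properties.

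\section{Closed Geodesics Through a Point of a Surface}\label{dimensiontwo}

We turn to Theorem \ref{surfaces}. Frauenfelder, Lange and Suhr \cite{FLSu} and Lange \cite{La} showed that the equality of lengths in the theorem of Gromoll and Grove can be deduced from the reversibility of the flow and the topology of the unit tangent bundle, which in their setting is Seifert fibered by the orbits. We use the same two ingredients. Since we have no fibration, we extract the information from linking numbers.

In the next three lemmas, $M$ is diffeomorphic to $\Sp^2$ and all geodesics through $p$ are closed. Let $L=S_pM$, and let $T$ be the constant value of $\tau$ on $L$ given by \eqref{constant}. For $w\in L$, let $c_w$ be the loop $t\mapsto\phi^t(w)$, $0\leq t\leq T$.

The manifold $Y=SM$ is diffeomorphic to $\RP^3$, so $H_1(Y;\Z)=\Z/2$. Once $Y$ is oriented, two disjoint $1$-cycles have a symmetric linking number $\lk\in\frac12\Z$, which is an integer if either cycle is null-homologous. Let $R_\theta:Y\to Y$ rotate each vector by the angle $\theta$, and put $\sigma=R_\pi$. Then $\sigma$ is isotopic to the identity and $\sigma\circ\phi^t=\phi^{-t}\circ\sigma$. No orbit is carried to itself by $\sigma$, since $\sigma(v)=\phi^t(v)$ would make $\phi^{t/2}(v)$ a fixed point of $\sigma$. If $c$ is a closed orbit, we write $\bar c$ for its image under $\sigma$, oriented by the flow. As a cycle, $\bar c=-\sigma_*c$.

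\begin{lem}[Equal Lengths]\label{equal}
Every point of $L$ has least period $T$.
\end{lem}

\begin{proof}
Let $v\in L$ have least period $l=T/k$, and let $c$ be its orbit, traversed once. The set $c\cap L$ is finite and does not contain $-v$. So there is an arc $J\subset L$ from some $u\in c\cap L$ to $-v$ that meets $c$ only at $u$. The loops $c_w$ with $w\in J\setminus\{u\}$ vary continuously and avoid $c$. Therefore
\begin{equation}\label{far}
\lk(c_w,c)=\lk(c_{-v},c)=k\lk(\bar c,c).
\end{equation}

We compute the same number for $w$ close to $u$. Trivialize the oriented plane bundle $\ker\alpha$ along $c$, and use this to identify a tubular neighborhood of $c$ with $c\times D^2$. Let $c'$ be a parallel copy of $c$ in this product and $\mu$ a meridian. Let $\xi\in T_uL$ point into $J$. Since $\phi^T$ is the identity on $L$, the path $t\mapsto d\phi^t_u(\xi)$, $0\leq t\leq T$, is a closed loop in $\R^2\setminus\{0\}$. Denote its winding number by $r$. If $w(\epsilon)$ parametrizes $J$ with $w(0)=u$ and $w'(0)=\xi$, then the $D^2$-coordinate of $\phi^t(w(\epsilon))$ is $\epsilon\,d\phi^t_u(\xi)+O(\epsilon^2)$, uniformly for $t\in[0,T]$. For small $\epsilon>0$, the loop $c_{w(\epsilon)}$ is thus homologous to $kc'+r\mu$ in the complement of $c$. Comparing with \eqref{far},
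$$\pm\frac rk=\lk(\bar c-c',c).$$
The cycle $\bar c-c'$ is homologous in $Y$ to $-2c$, and hence to zero. So $r/k$ is an integer.

Identify the circle of rays in $\R^2$ with $\R/\Z$. Following the linearized flow from $u$ for time $l$ defines an increasing map $F:\R\to\R$ which commutes with integer translations and lifts the action of $d\phi^l_u$ on rays. If $x$ represents the ray of $\xi$, then $F^k(x)=x+r$. Because $r/k$ is an integer, $x$ is a periodic point of the increasing map $F-r/k$, and so it is a fixed point. This means that $d\phi_u^l(\xi)=\lambda\xi$ with $\lambda>0$. As $\lambda^k=1$, we have $\lambda=1$. Lemma \ref{unipotent} now gives $T=\tau(u)\leq l$, so $k=1$.
\end{proof}

Call two closed geodesics \textit{distinct} if neither is a reparametrization of the other, in either direction. They then meet transversely. With each traversed once, let $i(\gamma,\gamma')$ be the number of pairs of parameters $(s,t)$ for which $\gamma(s)=\gamma'(t)$. We need the following standard computation with Birkhoff's annulus.

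\begin{lem}\label{birkhoff}
If $\gamma$ and $\gamma'$ are distinct closed geodesics, with corresponding orbits $c$ and $c'$ in $Y$, then
$$i(\gamma,\gamma')=2\,\big|\lk(c',c)+\lk(c',\bar c)\big|.$$
\end{lem}

\begin{proof}
The immersed annulus $(s,\theta)\mapsto R_\theta(\dot\gamma(s))$, $0\leq\theta\leq\pi$, has boundary $\pm(c+\bar c)$. Its interior is connected and transverse to the flow, so all of its intersections with $c'$ have the same sign. They correspond to the pairs $(s,t)$ at which $\gamma'$ crosses $\gamma$ from right to left. These are half of all crossings, since closed curves on a sphere have algebraic intersection number zero.
\end{proof}

We do not yet know that the orbits through $L$ sweep out an embedded torus, because a geodesic might pass through $p$ several times. The next lemma gets around this by finding a symmetric torus inside their union.

\begin{lem}[A Symmetric Torus]\label{torus}
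There is a topological torus $\Lambda_0\subset Y$, invariant under $\sigma$ and made up of orbits through $L$, such that all pairs of different orbits in $\Lambda_0$ have the same linking number, equal to $\pm\frac12$.
\end{lem}

\begin{proof}
Let $\Lambda$ be the union of the orbits through $L$. It is compact, and by Lemma \ref{equal} the flow defines a free action of $\R/T\Z$ on it. The quotient $G$ is a Hausdorff space and a continuous image of $L$, so it is arcwise connected. The map $\sigma$ induces an involution of $G$ without fixed points. Take an arc in $G$ whose endpoints are exchanged by $\sigma$. Among its subarcs with this property, compactness provides one, say $J$, whose parameter interval is shortest. Then $J$ and $\sigma(J)$ meet only at their endpoints, so $G_0=J\cup\sigma(J)$ is a $\sigma$-invariant circle. Let $\Lambda_0\subset\Lambda$ be its preimage.

We first check that $\Lambda_0$ is a locally flat torus. Let $\Sigma$ be an open disc transverse to the flow through a point $z\in\Lambda_0$. If $\Sigma$ is small, no orbit in $\Lambda$ meets it twice. Otherwise there would be points $z_j$ and $\phi^{t_j}(z_j)$ of $\Sigma\cap\Lambda$, both tending to $z$, with $0<|t_j|\leq T/2$. Since $z$ has least period $T$, this would force $t_j\to0$, contrary to transversality. The projection $\Sigma\cap\Lambda_0\to G_0$ is therefore injective, and it is also continuous and open. It follows that $\Lambda_0\to G_0$ is a principal circle bundle, so $\Lambda_0$ is a torus. It also follows that $\Sigma\cap\Lambda_0$ is a topological $1$-manifold, closed in $\Sigma$. This is locally flat in $\Sigma$ by the Schoenflies Theorem, and taking a product with an interval of the flow shows that $\Lambda_0$ is locally flat in $Y$.

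Since $\Lambda_0$ and $Y$ are orientable, $\Lambda_0$ is two-sided, and so it has a neighborhood of the form $\Lambda_0\times(-1,1)$ by Brown's Theorem \cite{Br}. As $H_1(Y;\Q)=0$, it divides $Y$ into two compact pieces $Y_+$ and $Y_-$. The involution $\sigma$ preserves the orientation of $G_0$, where it has no fixed points, and reverses the orientation of the orbits. So it reverses the orientation of $\Lambda_0$. It preserves that of $Y$, and must therefore exchange $Y_+$ and $Y_-$.

For a cycle $y$ in $\Lambda_0$, let $y^\pm$ be its push-offs into $Y_\pm$. Consider the Seifert form
$$S(x,y)=\lk(x,y^+)\in\tfrac12\Z,\qquad x,y\in H_1(\Lambda_0;\Z).$$
We have $S(y,x)=\lk(x,y^-)$. Writing $x\cdot y$ for the intersection number in $\Lambda_0$, this gives
\begin{equation}\label{seifert}
S(x,y)-S(y,x)=\pm\,x\cdot y,\qquad S(\sigma_*x,\sigma_*y)=S(y,x).
\end{equation}
Moreover, $S$ is degenerate. Indeed, the Mayer--Vietoris sequence gives an isomorphism
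$$H_1(\Lambda_0;\Q)\cong H_1(Y_+;\Q)\oplus H_1(Y_-;\Q),$$
and the two summands have dimension one because $Y_+$ and $Y_-$ are homeomorphic. For some $y\neq0$, the cycle $y^+$ thus bounds a rational chain in the interior of $Y_+$, and then $S(\cdot,y)=0$.

Let $c\in H_1(\Lambda_0;\Z)$ be the class of an orbit. Lift $J$ to a path in $\Lambda_0$ from some point $z$ to $\sigma(z)$, follow this path by its image under $\sigma$, and let $b$ be the class of the resulting loop. Then $b,c$ is a basis, $\sigma_*b=b$ and $\sigma_*c=-c$. By \eqref{seifert}, $S(b,c)=-S(c,b)=\pm\frac12$. Hence
$$0=\det S=S(b,b)\,S(c,c)+\tfrac14.$$
Both factors lie in $\frac12\Z$, so $S(c,c)=\pm\frac12$. Finally, two different orbits in $\Lambda_0$ have linking number $S(c,c)$, since one can be pushed into $Y_+$ without meeting the other.
\end{proof}

We can now finish the argument.

\begin{theoremthree}[Simplicity in Dimension 2]
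Let $M$ be a surface, and suppose that $\gamma_v$ is closed for all but countably many $v\in S_pM$. Then $M$ is diffeomorphic to $\Sp^2$ or $\RP^2$, and all geodesics through $p$ are simple closed curves of the same length.
\end{theoremthree}

\begin{proof}
By Theorem \ref{legendrian}, all geodesics through $p$ are closed with a common period. The Bott--Samelson Theorem shows that $M$ is compact with finite fundamental group, so it is a sphere or a projective plane.

Suppose first that $M$ is a sphere. By Lemma \ref{equal}, each $\gamma_w$ with $w\in L$ has least period $T$. Since in addition no orbit is preserved by $\sigma$, any self-intersection of $\gamma_w:\R/T\Z\to M$ is transverse. The set of $w\in L$ for which $\gamma_w$ is not simple is therefore open. Its complement is open as well, because a $C^1$-small perturbation of an embedded circle is embedded. As $L$ is connected, it suffices to find one simple geodesic through $p$.

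Let $\Lambda_0$ be as in Lemma \ref{torus}. The compact set $L\cap\Lambda_0$ is infinite, so it contains a point $w$ and a sequence $w_j\to w$ with $w_j\neq w$. The orbits $c_w$ and $c_{-w}$ meet $L$ in finite sets, so $\gamma_{w_j}$ is distinct from $\gamma_w$ for large $j$. The three orbits $c_w$, $c_{-w}$ and $c_{w_j}$ lie in $\Lambda_0$, and Lemmas \ref{birkhoff} and \ref{torus} give
\begin{equation}\label{two}
i(\gamma_w,\gamma_{w_j})=2.
\end{equation}
One of the pairs counted here is $(0,0)$. If $\gamma_w(s)=\gamma_w(t)$ with $s\neq t$ in $\R/T\Z$, then by transversality there would be two more pairs for large $j$, one near $(s,t)$ and one near $(t,s)$. This contradicts \eqref{two}, so $\gamma_w$ is simple. The theorem is proved for spheres.

We also record that on a sphere any two distinct geodesics through $p$ meet exactly twice. Since these geodesics are simple, they correspond bijectively to the lines in $T_pM$. The space of pairs of different lines is connected, and $i$ is locally constant on it by transversality. So the claim follows from \eqref{two}.

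Now suppose that $M$ is a projective plane. Let $a$ be the deck involution of its universal cover, and let $\tilde p$ lie over $p$. The case of the sphere applies at $\tilde p$ and at $a(\tilde p)$, so the geodesics through these points are simple and have a common length $T$. Let $\gamma$ be one of the geodesics through $\tilde p$. We claim that $a(\gamma)=\gamma$ as sets.

If not, then $\gamma$ and $a(\gamma)$ meet exactly twice, for the following reason. If $\gamma$ contains $a(\tilde p)$, then both curves pass through $\tilde p$ and the previous observation applies. If $\gamma$ does not contain $a(\tilde p)$, then it is transverse to every geodesic through $a(\tilde p)$, and so meets all of them equally often. One of them is $a(\gamma)$. Another passes through $\tilde p$, and that one meets $\gamma$ twice.

Let $D$ be a closed disc bounded by $\gamma$. Two simple closed curves on a sphere that cross exactly twice cut it into four bigons, and $D\cap a(D)$ is one of them. This is a closed disc invariant under $a$, which is impossible by Brouwer's Theorem since $a$ has no fixed points. So $a(\gamma)=\gamma$. The map $a$ acts on this circle as an isometry without fixed points and of order two, that is, as a half turn. Thus $\gamma$ projects to a simple closed geodesic of length $T/2$.
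\end{proof}

\subsection{Remarks}
Theorem \ref{legendrian} gives a new proof of Wadsley's Theorem for Reeb flows on connected manifolds. In Darboux coordinates with $\alpha=dz-\sum y_i\,dx_i$, the level sets of the maps $(x,z)$ and $(y,z-x\cdot y)$ are Legendrian. If all orbits are closed, then $\tau$ is finite and locally constant along these level sets by \eqref{constant}. It is also constant along orbits, and hence it is locally constant on $N$.

Equality of the least periods, on the other hand, cannot be added to Theorem \ref{pointed} or Theorem \ref{legendrian}. Through each point of the round lens space $L(3,1)$ there are closed geodesics with least periods $2\pi/3$ and $2\pi$. Katok's examples with rational parameter \cite{Zi} show that Theorem \ref{surfaces} fails for non-reversible Finsler metrics on $\Sp^2$.

Finally, we have answered Besse's question only when the geodesics close up smoothly, apart from a thin set of directions. We do not settle the general case, in which they may come back to $p$ with a corner. For such a loop, the differential of the flow is a map between two different tangent spaces of $SM$. It cannot be iterated, and Lemma \ref{closed} does not apply.

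\end{document}
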